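# Categorical Donaldson–Thomas theory of $\mathbb A^3$ over the integers and Schur algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pădurariu and Toda decomposed the DT category of the Hilbert scheme of points on $\mathbb C^3$ into Hall products of quasi-BPS categories. We prove this decomposition over $\mathbb Z$ and over fields of every characteristic, and we compute all of its summands. The quasi-BPS category of length $d$ and weight $v$ is the derived category of graded modules over an explicit ring which depends only on $\gcd(d,v)$. This ring is an integral Schur algebra of an elliptic curve. For coprime $d$ and $v$, one obtains the category of matrix factorizations of the zero function on $\mathbb A^3$.

## 1. Introduction

### 1.1. DT categories of points

Let $\Bbbk$ be a regular noetherian ring of finite Krull dimension, for example $\mathbb Z$ or a field. For $d,r\ge1$ and $V=\Bbbk^d$, consider
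$$\mathcal N_r(d)=\big(V^{\oplus r}\oplus \operatorname{End}(V)^{\oplus3}\big)^{\rm ss}/GL(V),\qquad W=\operatorname{Tr}Z[X,Y].$$
A point is semistable if its $r$ vectors generate $V$ under $X,Y,Z$. The critical locus of $W$ is the Quot scheme of length $d$ quotients of $\mathcal O_{\mathbb A^3}^{\oplus r}$.

Let $\mathcal{DT}_r(d)$ be the category of matrix factorizations of $W$ on $\mathcal N_r(d)$ which are equivariant for the torus $\mathbb G_m^3$ scaling $X,Y,Z$. This is the graded $T$-equivariant DT category of [PT1]. It determines the other three versions considered there, see Subsection 3.4.

For $\Bbbk=\mathbb C$ and $r=1$, the main theorem of [PT1] decomposes this category into Hall products of quasi-BPS categories $\mathbb S(d_i)_{v_i}$. These are defined by weight conditions, and [PT1] computes their localized K-theory. Our purpose is to determine the categories themselves, integrally.

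### 1.2. The Schur algebras

Consider the ring
$$R_n=\mathbb Z[z_1,\dots,z_n]\otimes\wedge[\xi_1,\eta_1,\dots,\xi_n,\eta_n],$$
where $\xi_i,\eta_i,z_i$ have bidegrees $(1,0),(0,1),(1,1)$. Let $\mathsf H_n\subset R_n^{\mathfrak S_n}$ be the subring generated by $\sum_iz_i^j\xi_i$ and $\sum_iz_i^j\eta_i$ for $j\ge0$, and by the coefficients of
$$\mathsf e(t)=\prod_i(1-tz_i),\qquad \gamma(t)=\prod_i\Big(1+\frac{t\,\xi_i\eta_i}{1-tz_i}\Big).$$
For a composition $\mathbf n=(n_1,\dots,n_l)$ of $n$, put $\mathsf H_{\mathbf n}=\bigotimes_i\mathsf H_{n_i}\subset R_n$. Set
$$\zeta_{ij}=1+\frac{(\xi_i-\xi_j)(\eta_i-\eta_j)}{z_i-z_j}.$$

We define $\mathsf A_n$ to be the bigraded ring of operators on $\bigoplus_{\mathbf n}\mathsf H_{\mathbf n}\otimes\mathbb Q$ generated by the following.

- *Multiplications* by elements of $\mathsf H_{\mathbf n}$ on the summand $\mathbf n$, extended by zero.
- *Splits*, given on one part of a composition by the inclusion $\mathsf H_{a+b}\subset \mathsf H_a\otimes\mathsf H_b$.
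- *Merges*, given on two adjacent parts by
$$f\mapsto\sum_{w\in\mathfrak S_{a+b}/\mathfrak S_a\times\mathfrak S_b}w\Big(f\prod_{i\le a<j}\zeta_{ij}\Big).$$

### 1.3. Semiorthogonal decompositions and their summands

For a bigraded ring $\mathsf A$, write $D^b_{\rm gr}(\mathsf A)$ for the bounded derived category of finitely generated bigraded right modules.

**Theorem 1.1** (Theorems 3.1, 4.1 and 5.1). *For all $d\geq 1$ and $v\in\mathbb Z$, there is an equivalence*
$$\mathbb S(d)_v\simeq D^b_{\rm gr}(\mathsf A_{\gcd(d,v)}\otimes\Bbbk).$$
*For every $\mu\in\mathbb R$, Hall products give a semiorthogonal decomposition*
$$\mathcal{DT}_r(d)=\Big\langle D^b_{\rm gr}(\mathsf A_{n_1}\otimes\cdots\otimes\mathsf A_{n_l}\otimes\Bbbk)\Big\rangle,\qquad n_i=\gcd(d_i,v_i).$$
*It has one summand for each tuple $(d_i,v_i)_{i=1}^l$ with $\sum d_i=d$ and*
$$\mu\le \frac{v_1}{d_1}<\dots<\frac{v_l}{d_l}<\mu+r.$$

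For $\Bbbk=\mathbb C$, $r=1$ and $\mu=0$, these are the summands of [PT1, Theorem 1.1].

**Corollary 1.2.**

1. *If $\gcd(d,v)=1$, then $\mathbb S(d)_v$ is equivalent to the category of $\mathbb G_m^3$-equivariant matrix factorizations of $0$ on $\mathbb A^3_\Bbbk$.*
2. *Over any field, the simple graded $\mathsf A_n\otimes\Bbbk$-modules, up to shift, are indexed by the partitions of $n$. Their total number over all summands of $\mathcal{DT}_1(d)$ is the number of plane partitions of $d$.*
3. *Let $n=\gcd(d,v)$, and let $\Bbbk$ be a field in which $n!\neq0$. Then $K_0(\mathbb S(d)_v)$ is free over $\mathbb Z[q_1^{\pm1},q_2^{\pm1}]$, with a basis indexed by the partitions of $n$.*

For $\Bbbk=\mathbb C$, part (3) is the K-theoretic McKay isomorphism proposed in the introduction of [PT1].

### 1.4. Generators of quasi-BPS categories

Koszul duality in $X$ and $Y$ turns factorizations into modules over a family of Clifford algebras parametrized by $Z$. Restriction to companion matrices then gives an exact functor. On $\mathbb S(d)_v$, this functor is corepresented by an object $E_{d,v}$ induced from Hessenberg matrices.

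We show that Hall products of these objects of a fixed slope have morphisms only in cohomological degree zero, and that they detect all objects. We then compute their endomorphism ring using explicit central operators. Every step is valid integrally.

### 1.5. Relation with earlier work

The following results are all over $\mathbb C$.

- The paper [PT2] proves a support lemma and defines a coproduct by taking extremal weights. It also computes the K-theory modulo torsion in the coprime case. The coprime equivalence is expected in [PT4].
- The paper [PT3] extends the decomposition of [PT1] to framed symmetric quivers.
- Bu–Pădurariu–Toda [BPT] construct such decompositions for a large class of stacks.
- Bezrukavnikov–Losev–Ma [BLM] describe the coprime generators on a multiplicative commuting stack by Hodge modules, and construct symmetric group actions on their Hall powers.

Section 3 adapts the methods of [ŠV, HL, HLS, PT1] to groups which are not linearly reductive. The ordering by a norm is taken from [BPT]. Our restriction functors follow [PT2], and $E_{d,v}$ is a variant of the object $\mathcal E_{d,v}$ of [PT1].

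The split and merge formulas are those of Maksimau–Minets [MM]: the algebra $\mathsf A_n\otimes\mathbb Q$ is their Schur algebra of an elliptic curve. For $\mathbb P^1$ they also study an integral form generated by tautological classes. The basis in Subsection 5.5 is modelled on theirs.

An elliptic curve is to be expected here from geometric Langlands duality in genus one, see [LNY, BLM]. Our exact functor is an analogue of the Whittaker functional of [FR, NT]. We use no results from that theory.

### 1.6. Further directions

We do not compute the morphisms between different summands of $\mathcal{DT}_r(d)$. We also do not prove that the summands are indecomposable, which is expected in [PT1].

### 1.7. Structure of the paper

Section 2 sets up Clifford modules, induction and restriction. Section 3 constructs the semiorthogonal decomposition. Section 4 identifies each summand with the derived category of a ring, and Section 5 computes that ring.

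## 2. Preliminaries

### 2.1. Notations

The letter $G$ denotes a product of general linear groups, embedded block diagonally in $GL_d$, with Lie algebra $\mathfrak g$. Let $B\subset G$ be the upper triangular subgroup, and $\mathfrak n\subset\mathfrak g$ the strictly upper triangular matrices. Weights and cocharacters of the diagonal torus are both identified with $\mathbb Z^d$.

For a cocharacter $\lambda$, let $P_\lambda$ be the parabolic subgroup with Lie algebra $\mathfrak g^{\lambda\ge0}$ and Levi subgroup $G^\lambda$. For a parabolic $P$ with Levi subgroup $L$, we write $\mathfrak p=\mathfrak l\oplus\mathfrak u$.

Restrictions and fibres are derived. The weights of a complex are those of its cohomology.

### 2.2. Matrix factorizations and Clifford modules

For $Z\in\mathfrak g$ put $\omega_Z(a,b)=\operatorname{Tr}Z[a,b]$. For a direct summand $\mathfrak a\subset\mathfrak g$, let $\mathrm{Cl}(\mathfrak a)$ be the $\Bbbk[\mathfrak g]$-algebra generated by symbols $\xi(a),\eta(a)$, linear in $a\in\mathfrak a$, subject to
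$$\xi(a)^2=\eta(a)^2=0,\qquad \xi(a)\eta(b)+\eta(b)\xi(a)=\omega_Z(a,b).$$
Give $\xi(a)$, $\eta(a)$ and the entries of $Z$ the bidegrees $(1,0),(0,1),(1,1)$.

Let $D(G)$ be the bounded derived category of finitely generated bigraded $G$-equivariant $\mathrm{Cl}(\mathfrak g)$-modules. Let $D^-(G)$ consist of the bounded above complexes with finitely generated cohomology, taken in the left completed derived category. We sum $\operatorname{Hom}$ and $\operatorname{RHom}$ over all bidegrees, with the usual sign rule for odd maps.

Koszul duality (cf. [BEH]) identifies $D(G)$ with the category of $\mathbb G_m^3$-equivariant factorizations of $W$ on $\mathfrak g^3/G$, by
$$M\mapsto\big(M\otimes\Bbbk[X,Y],\ d_M+\xi(X)+\eta(Y)\big).\tag{2.1}$$
The usual proof works over $\Bbbk$. Full faithfulness follows from the Koszul resolution of a Clifford module, written with divided powers of $\mathfrak g\oplus\mathfrak g$. The inverse sends a factorization to a complex of Clifford modules whose underlying complex is its restriction to $X=Y=0$, hence bounded and coherent. Twists by characters of $\mathbb G_m^3$ correspond to combined shifts of bidegree and cohomological degree.

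### 2.3. Polytopes and quasi-BPS categories

For $M\in D^-(G)$, let $\operatorname{wt}(M)\subset\mathbb Z^d$ be the set of weights of its fibre at $Z=0$. By the graded Nakayama lemma, the $\lambda$-weights of $M|_{\mathfrak g^\lambda}$ form the set $\langle\lambda,\operatorname{wt}M\rangle$.

Consider the Minkowski sum over the positive roots
$$\nabla_G=\sum_{\alpha>0}[-\alpha,\alpha].$$
The maximum of $\lambda$ on $\nabla_G$ is $h(\lambda)=\langle\lambda,\det\mathfrak g^{\lambda>0}\rangle$. It is attained on the face $\det\mathfrak g^{\lambda>0}+\nabla_{G^\lambda}$.

For $\sigma\in\mathbb Q^d$ constant on the blocks of $G$, define
$$\mathbb S(G)_\sigma=\{M\in D(G):\operatorname{wt}(M)\subset\sigma+\nabla_G\}.$$
Define $\mathbb S^-(G)_\sigma\subset D^-(G)$ by the same condition. For $G=GL_d$ and $\sigma=(v/d,\dots,v/d)$, we write $\mathbb S(d)_v$.

Put
$$r_\lambda M=M|_{\mathfrak g^\lambda}\otimes(\det\mathfrak g^{\lambda>0})^{-1}\in D^-(G^\lambda).$$
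The defining condition says that, for every $\lambda$, the $\lambda$-weights of $r_\lambda M$ are at most $\langle\lambda,\sigma\rangle$.

We will use two elementary facts about $\lambda$-weights.

**(W1)** Consider a bounded above complex of finite modules over a polynomial ring whose variables have weights $\le0$. If its restriction to the fixed locus has weights $\le c$, then so does the complex, and the parts of weight $c$ agree.

**(W2)** Consider derived invariants for a unipotent group whose Lie algebra has weights $\ge0$, or for an exterior algebra whose generators have weights $\geq 0$. This operation preserves the bound "weights $\le c$". If those weights are $>0$, it leaves the part of weight $c$ unchanged.

The first follows by filtering by powers of the ideal of the fixed locus. The second follows from the standard cochain complexes, and passes to unbounded complexes by truncation.

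### 2.4. Induction and restriction

Let $\mathfrak a,\mathfrak b\subset\mathfrak g$ be $P$-stable direct summands. Let $\pi\colon G\times^P\mathfrak b\to\mathfrak g$ be the action map, with relative dualizing complex $\omega_\pi$. For a $P$-equivariant complex $A$ of $\mathrm{Cl}(\mathfrak a)|_{\mathfrak b}$-modules, put
$$\operatorname{Ind}(A)=R\pi_*\big(\mathrm{Cl}(\mathfrak g)\otimes_{\mathrm{Cl}(\mathfrak a)}A\otimes\omega_\pi\big).$$
By Grothendieck duality, $\operatorname{Ind}$ is left adjoint to $M\mapsto M|_{\mathfrak b}$.

For $A\in D(L)$, let $q^*A$ be its pull-back to $\mathfrak p$, with $\xi(\mathfrak u)$ and $\eta(\mathfrak u)$ acting by zero. Taking $\mathfrak a=\mathfrak b=\mathfrak p$, we define the Hall product
$$m_P(A)=\operatorname{Ind}(q^*A\otimes\det\mathfrak u).$$
It is transitive in $P$. On factorizations, the dualizing complex of $p\colon\mathfrak p^3/P\to\mathfrak g^3/G$ acts as $(\det\mathfrak u)^{-2}$, since its shift cancels its $\mathbb G_m^3$-weight. Hence
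$$m_P(A)=p_*q^*\big(A\otimes(\det\mathfrak u)^{-1}\big).$$
This is the twisted Hall product of [PT1], and it commutes with dualizing factorizations.

**Lemma 2.1.** *Let $A\in D(G^\lambda)$ have pure $\lambda$-weight $c$. Let $M\in D^-(G)$ be such that $r_\lambda M$ has weights $\le c$. Then*
$$\operatorname{RHom}(m_{P_\lambda}A,M)=\operatorname{RHom}(A,(r_\lambda M)_c).$$
*If $M$ is bounded, then also*
$$\operatorname{RHom}(M,m_{P_{-\lambda}}A)=\operatorname{RHom}((r_\lambda M)_c,A).$$

*Proof.* By adjunction, $\operatorname{RHom}(m_{P_\lambda}A,M)$ is $\operatorname{RHom}$ from $A$ to the derived invariants of $M|_{\mathfrak p}\otimes(\det\mathfrak u)^{-1}$ under the unipotent radical and $\wedge(\mathfrak u\oplus\mathfrak u)$. By (W1) and (W2), the weight $c$ part of these invariants is $(r_\lambda M)_c$. The second formula follows by dualizing factorizations. ∎

**Lemma 2.2.** *The complex $\operatorname{Ind}(A)|_{\mathfrak g^\lambda}$ has a finite filtration, functorial in $A$, indexed by the $P_\lambda$-orbits on $G/P$. Closed unions of orbits give subobjects.*

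*Let $a,b,p$ be the ranks of the positive weight parts of $\mathfrak g/\mathfrak a$, $\mathfrak g/\mathfrak b$, $\mathfrak g/\mathfrak p$. Put*
$$\mathcal L=\det\big((\mathfrak g/\mathfrak a)^{\lambda>0}\big)^{2}\otimes\det\big((\mathfrak g/\mathfrak b)^{\lambda>0}\big)\otimes\det\big((\mathfrak g/\mathfrak p)^{\lambda>0}\big)^{-1}[p-b],$$
*in bidegree $(a-b,a-b)$. Suppose that $A|_{\mathfrak b^\lambda}$ has weights $\le c$, with weight $c$ part $A_c$. Then the piece for the orbit of the base point has weights $\le c+\langle\lambda,\mathcal L\rangle$. Its part of that weight is $\operatorname{Ind}(A_c\otimes\mathcal L)$, induced to $G^\lambda$ from $(P^\lambda,\mathfrak a^\lambda,\mathfrak b^\lambda)$.*

*The other pieces are obtained by conjugating $(P,\mathfrak a,\mathfrak b,A)$ by the Weyl group.*

*Proof.* Factor $\pi$ through $G/P\times\mathfrak g$, restrict to $\mathfrak g^\lambda$, and filter by local cohomology along the orbits. The orbit of the base point is an affine bundle over $G^\lambda/P^\lambda$. Expand along this fixed component.

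The directions of weight zero give the induction functor for $G^\lambda$. Up to filtration, the other directions contribute three factors.

- Clifford induction gives $\wedge\big((\mathfrak g/\mathfrak a)^{\lambda\ne0}\big)^{\otimes2}$.
- The Koszul complex of $\mathfrak b\subset\mathfrak g$, with its dualizing twist, gives $\bigoplus_j\wedge^j\big((\mathfrak g/\mathfrak b)^{\lambda\ne0}\big)[-j]$.
- Local cohomology, twisted by the dualizing complex of $G/P$, gives $\det\big((\mathfrak g/\mathfrak p)^{\lambda>0}\big)^{-1}[p]$ tensored with symmetric and divided powers of modules of negative weight.

The product of the top weight parts of these factors is $\mathcal L$. ∎

**Corollary 2.3.** *Let $A\in D(L)$. Suppose that $r_{w\lambda}A$ has $w\lambda$-weights $\le c$ for every $w$ in the Weyl group of $G$. Then $r_\lambda m_PA$ has weights $\le c$. Its weight $c$ part is filtered by the Hall products in $G^\lambda$ of the conjugates of $(r_{w\lambda}A)_c$, one for each $P_\lambda$-orbit on $G/P$.*

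*In particular, let $C$ be a closed convex set stable under the Weyl group of $G$. If $\operatorname{wt}(A)\subset C+\nabla_L$, then $\operatorname{wt}(m_PA)\subset C+\nabla_G$.*

*Proof.* Here $\mathcal L=(\det\mathfrak u^{\lambda<0})^{-2}$, with no shift, and
$$\det\mathfrak u\otimes\mathcal L=\det\mathfrak u^\lambda\otimes\det\mathfrak g^{\lambda>0}\otimes(\det\mathfrak l^{\lambda>0})^{-1}.$$
Apply Lemma 2.2. ∎

For $P=P_\lambda$ and $M\in\mathbb S^-(G)_\sigma$, put
$$\Delta_PM=(r_\lambda M)_{\langle\lambda,\sigma\rangle}\in\mathbb S^-(L)_\sigma.$$
These functors are transitive in $P$. By the results above, $m_P$ maps $\mathbb S(L)_\sigma$ to $\mathbb S(G)_\sigma$. Its right adjoint is $\Delta_P$, and its left adjoint is $\Delta_{P^-}$, where $P^-$ is the opposite parabolic.

## 3. The semiorthogonal decomposition

### 3.1. Main theorem

In this section $G=GL_d$. Let $\Sigma$ be the set of $\sigma\in\mathbb Q^d$ consisting of $d_1$ entries $v_1/d_1$, then $d_2$ entries $v_2/d_2$, and so on, where $v_i\in\mathbb Z$ and $v_1/d_1<\dots<v_l/d_l$. Put
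$$\mathbb S_\sigma=\mathbb S(G^\sigma)_\sigma,\qquad m_\sigma^\pm=m_{P_{\pm\sigma}}.$$
Let $\mathrm{pr}\colon\mathcal N_r(d)\to\mathfrak g^3/G$ be the projection.

**Theorem 3.1.** *For $\sigma\in\Sigma\cap[\mu,\mu+r)^d$, the functors $\mathrm{pr}^*m^-_\sigma\colon\mathbb S_\sigma\to\mathcal{DT}_r(d)$ are fully faithful. Their images form a semiorthogonal decomposition, ordered first by increasing $\sum v_i$ and then by decreasing $\sum v_i^2/d_i$.*

Choose $\nu\in\mathbb Q$ such that every fraction $s$ with denominator at most $d$ satisfies $|s-\nu|<r/2$ if $s\in[\mu,\mu+r)$, and $|s-\nu|>r/2$ otherwise. We also write $\nu$ for $(\nu,\dots,\nu)$.

### 3.2. The unframed category

Let $D_{\le\rho}\subset D(G)$ consist of the objects whose weights have Euclidean distance at most $\rho$ from $\nu+\nabla_G$. Define $D_{<\rho}$ similarly. Only finitely many distances occur below any given bound.

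**Proposition 3.2.** *Let $\sigma\in\Sigma$ and $\rho=\|\sigma-\nu\|$.*

1. *The functors $m^\pm_\sigma\colon\mathbb S_\sigma\to D_{\le\rho}$ are fully faithful.*
2. *If $\sigma'\in\Sigma$, $\sigma'\ne\sigma$ and $\|\sigma'-\nu\|\le\rho$, then $\operatorname{RHom}(m^-_{\sigma'}\mathbb S_{\sigma'},m^-_\sigma\mathbb S_\sigma)=0$.*
3. *Choose one sign for each $\sigma'\in\Sigma$ with $\|\sigma'-\nu\|=\rho$. Then $D_{\le\rho}$ is generated by $D_{<\rho}$ and the corresponding categories $m^\pm_{\sigma'}\mathbb S_{\sigma'}$.*

*Proof.* For $\chi\in\mathbb Z^d$, let $\sigma(\chi)$ be $\chi$ minus its nearest point in $\nabla_G$. Then $\sigma(\chi)=\sigma$ exactly when
$$\chi\in\sigma+\det\mathfrak g^{\sigma>0}+\nabla_{G^\sigma}.$$
Summing coordinates over each block shows that $\sigma(\chi)$ is always a permutation of an element of $\Sigma$. The distance from $\chi$ to $\nu+\nabla_G$ is $\|\sigma(\chi)-\nu\|$.

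Let $\lambda$ be an integral positive multiple of $\sigma-\nu$. For a weight $\chi$ of $M\in D_{\le\rho}$, the Cauchy–Schwarz inequality gives
$$\langle\lambda,\chi\rangle-h(\lambda)\le\langle\lambda,\sigma\rangle,$$
with equality exactly when $\sigma(\chi)=\sigma$. Thus $\Delta_\sigma M:=(r_\lambda M)_{\langle\lambda,\sigma\rangle}$ lies in $\mathbb S_\sigma$. It vanishes exactly when $M$ has no weight $\chi$ with $\sigma(\chi)=\sigma$.

By Corollary 2.3, $m^\pm_\sigma$ takes values in $D_{\le\rho}$. By Lemma 2.1, $\Delta_\sigma$ is right adjoint to $m^+_\sigma$ and left adjoint to $m^-_\sigma$.

Suppose that $\|\sigma'-\nu\|=\rho$. By Cauchy–Schwarz again, a piece of $\Delta_{\sigma'}m_\sigma^\pm A$ in Corollary 2.3 can be nonzero only if $w\sigma'=\sigma$. Hence
$$\Delta_\sigma m^\pm_\sigma\cong\mathrm{id},\qquad \Delta_{\sigma'}m^\pm_\sigma=0\quad\text{for }\sigma'\ne\sigma.$$
This proves (1) and (2).

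For (3), replace $M$ by the cone of $M\to m^-_\sigma\Delta_\sigma M$, or of $m^+_\sigma\Delta_\sigma M\to M$. This kills $\Delta_\sigma M$ and preserves the other $\Delta_{\sigma'}M$ up to shift. After finitely many such steps we reach $D_{<\rho}$. ∎

### 3.3. Proof of Theorem 3.1

Let $\mathcal X^f=(\mathfrak g^3\times V^{\oplus r})/G$.

**Step 1.** *Let $M,M'\in D(G)$ have weights in $\nu+(-r/2,r/2)^d+\nabla_G$. Then morphisms between their pull-backs are the same on $\mathcal X^f$ and on $\mathcal N_r(d)$.*

The unstable locus is stratified by the rank $a<d$ of the subrepresentation $V_1$ generated by the framing vectors. Put $b=d-a$ and $\lambda=(0^a,(-1)^b)$. The stratum is an open part of $(\mathfrak p_\lambda^3\times V_1^{\oplus r})/P_\lambda$, defined by a condition on the $\lambda$-fixed locus. Its normal bundle $N$ has rank $2ab+rb$, and all its weights are $-1$.

The perfect complex $K=R\mathcal Hom_{\mathcal O_{\mathfrak g}}(M,M')$ has weights $<2ab+rb$ on the fixed locus. The local cohomology of its pull-back along the stratum is filtered by shifts of $K\otimes\det N$ tensored with divided powers of $N$. All of these have negative weights. By (W1) and (W2), they have no cohomology on the stratum. So $K$ has the same cohomology on $\mathcal X^f$ and on $\mathcal N_r(d)$.

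By (2.1), the Hom complex of the two factorizations is the total complex of a double complex whose columns are built from $\mathbb G_m^3$-twists of $K$. Both resulting spectral sequences converge. On $\mathcal X^f$ the invariant sections form a complex bounded below, and $\mathcal N_r(d)$ has finite cohomological dimension. This proves the claim.

**Step 2.** *Full faithfulness and semiorthogonality.*

Step 1 applies to all the summands by Corollary 2.3. Nonconstant homogeneous functions on $V^{\oplus r}$ have negative weight for the centre of $G$. So on $\mathcal X^f$ there are no morphisms from a pull-back of central weight $v$ to one of central weight $v'<v$. For $v=v'$, the morphisms are those of $D(G)$. Now apply Proposition 3.2(1) and (2).

**Step 3.** *Generation.*

Every coherent factorization on $\mathcal N_r(d)$ extends to $\mathcal X^f$. There it can be represented by vector bundles. Filtering by the central weights of their generators expresses it through pull-backs from $D(G)$.

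We show by induction on $\rho$ that $\mathrm{pr}^*D_{\le\rho}$ is generated by the stated summands. By Proposition 3.2(3), it suffices to treat $\mathrm{pr}^*m^\pm_\sigma A$, with a sign of our choice, where $A\in\mathbb S_\sigma$, $\|\sigma-\nu\|=\rho$ and $\sigma\notin[\mu,\mu+r)^d$.

Suppose that $v_l/d_l>\nu+r/2$. Take $P=P_{-\sigma}$, so that the last block $Q$ is a quotient of $V$. Over the stable locus in $(\mathfrak p^3\times V^{\oplus r})/P$, the framing gives a nowhere vanishing section of $Q^{\oplus r}$. Its Koszul complex expresses $\mathrm{pr}^*m_PA$ through the objects
$$\mathrm{pr}^*m_P\big(A\otimes\wedge^j(Q^{\vee\oplus r})\big),\qquad j\ge1.$$
The weights of the added factor are $-\epsilon$, where $\epsilon\ne0$ is supported on the last block and $0\le\epsilon_i\le r$. Thus $\|\sigma-\epsilon-\nu\|<\rho$. By Corollary 2.3, these objects lie in $\mathrm{pr}^*D_{<\rho}$.

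If $v_1/d_1<\nu-r/2$, take $P=P_\sigma$. Now the first block $Q$ is a quotient of $V$, and the same argument works with $\wedge^j(Q^{\oplus r})$. ∎

### 3.4. Comparison and other versions

Let $\Bbbk=\mathbb C$, $r=1$ and $\mu=0$. The vector bundles defining the summands of [PT1] have weights in our polytopes. So each summand of [PT1] is contained in the corresponding one above. Both families are semiorthogonal decompositions, hence they coincide.

The other three versions of the DT category arise by restricting the equivariance to a subtorus $H\subset\mathbb G_m^3$. We take idempotent completions. Morphisms between restricted objects are sums of morphisms to twists by the characters trivial on $H$.

The restricted objects generate. Indeed, factorizations form a quotient of the coherent derived category of the derived zero fibre of $W$, and averaging over a torus is conservative on ind-coherent sheaves.

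Thus Theorem 3.1 holds in every version. The equivalences below are given by bigraded bimodules, so they descend as well.

## 4. Quasi-BPS categories as module categories

### 4.1. Construction of the generators

Let $G=GL_d$ and $s=v/d$. Let $\mathfrak h$ be the space of Hessenberg matrices, those with $Z_{ij}=0$ for $i>j+1$. For $Z\in\mathfrak h$, the form $\omega_Z$ vanishes on $\mathfrak n$. So $\Bbbk[\mathfrak h]$ is a $\mathrm{Cl}(\mathfrak n)$-module on which $\xi$ and $\eta$ act by zero.

Let $\psi$ be the weight with
$$\psi_1+\dots+\psi_a=\lfloor as\rfloor+a(d-a)\qquad(1\le a\le d).$$
Inducing from $(B,\mathfrak n,\mathfrak h)$, define
$$E_{d,v}=\operatorname{Ind}(\Bbbk[\mathfrak h]\otimes\psi).$$

Now let $G$ be any product of general linear groups, and let $\sigma$ be constant on its blocks. Let $E_G$ be the exterior product of the objects $E_{d_i,v_i}$, where $v_i$ is the sum of the entries of $\sigma$ in the $i$-th block. Put $E_G=0$ if some $v_i$ is not an integer. Set
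$$\mathbf E=\bigoplus_{P\supset B}m_P(E_L).$$

**Theorem 4.1.** *The complex $\operatorname{RHom}(\mathbf E,\mathbf E)$ is concentrated in cohomological degree zero. It equals $\mathsf B\otimes\Bbbk$ for a ring $\mathsf B$ which is free over $\mathbb Z$. The functor $\Phi=\operatorname{RHom}(\mathbf E,-)$ gives an equivalence*
$$\mathbb S(G)_\sigma\simeq D^b_{\rm gr}(\mathsf B\otimes\Bbbk).$$

By the Künneth formula, $\mathsf B$ is the tensor product of the corresponding rings for the factors of $G$.

**Lemma 4.2.** *We have $E_{d,v}\in\mathbb S(d)_v$. For every parabolic $P$, we have $\Delta_PE_G\cong E_L$.*

*Proof.* Apply Lemma 2.2 with $\lambda$ the indicator function of a subset $I$ of size $a$. Put $\theta_j=js-\lfloor js\rfloor\in[0,1)$, and let $\alpha_j$ be the simple roots. Then
$$\psi=(s,\dots,s)+\sum_{\alpha>0}\alpha-\sum_j\theta_j\alpha_j.$$

Let $\iota$ be the number of pairs $j<i$ with $j\notin I$ and $i\in I$. We have
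$$\Big\langle\lambda,\sum_{\alpha>0}\alpha\Big\rangle=a(d-a)-2\iota,\qquad \langle\lambda,\mathcal L\rangle=2\iota-\#\{j: j\notin I,\ j+1\in I\}.$$
The weights of the piece indexed by $I$ are therefore at most
$$as+a(d-a)-\sum_{j\in I,\ j+1\notin I}\theta_j-\sum_{j\notin I,\ j+1\in I}(1-\theta_j).$$
This proves the first claim.

The value $as+a(d-a)$ is reached only if $I=\{1,\dots,a\}$ and $as\in\mathbb Z$. In that case $\mathcal L$ is trivial, and the top part is $E_L\otimes\det\mathfrak u$. This proves the second claim for maximal parabolics containing $B$. Conjugation and transitivity give the general case. ∎

### 4.2. The Whittaker functor

Let $\mathfrak c\subset\mathfrak h$ be the space of companion matrices, identified with the space $\mathbb A^d$ of characteristic polynomials. For $Z\in\mathfrak c$, the kernel of $\omega_Z$ is $\mathfrak j=\langle1,Z,\dots,Z^{d-1}\rangle$.

The first basis vector is cyclic for $Z$ and is killed by $\mathfrak n$. Hence $\mathfrak n\cap\mathfrak j=0$ in every fibre, and $\mathfrak n$ is Lagrangian in $\mathfrak g/\mathfrak j$. Choosing a Lagrangian complement $\mathfrak n'$ gives
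$$\mathrm{Cl}(\mathfrak g)|_{\mathfrak c}\cong\wedge(\mathfrak j\oplus\mathfrak j)\otimes\operatorname{End}\big(\wedge(\mathfrak n'\oplus\mathfrak n')\big).$$

Let $\operatorname{Wh}(M)$ be the part of $M|_{\mathfrak c}$ killed by $\xi(\mathfrak n)$ and $\eta(\mathfrak n)$. Then
$$M|_{\mathfrak c}=\wedge(\mathfrak n'\oplus\mathfrak n')\otimes\operatorname{Wh}(M).\tag{4.1}$$
The functor $\operatorname{Wh}$ is exact, since $G\times\mathfrak c\to\mathfrak g$ is smooth. For products of general linear groups, we use products of these constructions.

**Lemma 4.3.** *For $M\in\mathbb S^-(G)_\sigma$, we have $\operatorname{RHom}(E_G,M)=\operatorname{Wh}(M)$. Consequently*
$$\Phi(M)=\bigoplus_{P\supset B}\operatorname{Wh}(\Delta_PM).$$

*Proof.* We treat $GL_d$; products are handled in the same way. By adjunction, $\operatorname{RHom}(E_{d,v},M)$ is the complex of derived invariants of $M|_{\mathfrak h}\otimes\psi^{-1}$ under $B$ and $\wedge(\mathfrak n\oplus\mathfrak n)$.

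Invert the functions $y_a=Z_{a+1,a}$ one at a time. The cone of the $a$-th step is filtered by
$$y_a^{-j}\,M|_{\{y_a=0\}}[y_1^{-1},\dots,y_{a-1}^{-1}]\otimes\psi^{-1},\qquad j\ge1.$$
Take $\lambda=(1^a,0^{d-a})$. Then $y_a$ has weight $1$, the other $y_b$ have weight $0$, and all coordinates on $\{y_a=0\}$ have weights $\le0$. By (W1) and the choice of $\psi$, the displayed complex has weights $\le-j$. By (W2), the cone has no derived invariants.

We may therefore restrict to the locus where all $y_a$ are invertible. Its quotient by $B$ is $\mathfrak c\times B\mathbb G_m$, and $\mathbb G_m$ acts trivially on $M\otimes\psi^{-1}$. Now use (4.1). The formula for $\Phi$ follows from Lemma 2.1. ∎

### 4.3. Factorization

Suppose that $\omega_Z$ is nondegenerate on a summand $\mathfrak a\subset\mathfrak g$ for all $Z$ in a subscheme $U$. Then $\mathrm{Cl}(\mathfrak a)|_U=\operatorname{End}(\wedge\mathfrak a)\otimes\mathcal O_U$. Hence
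$$M|_U=\wedge\mathfrak a\otimes K,\tag{4.2}$$
where $K$ is the part killed by $\eta(\mathfrak a)$.

For $P=P_\lambda$, put $\mathfrak m=\mathfrak g^{\lambda\ne0}$. Let $\mathfrak l^\circ\subset\mathfrak l$ be the open set where $\operatorname{ad}Z$ is invertible on $\mathfrak m$.

**Lemma 4.4.** *For $M\in\mathbb S^-(G)_\sigma$, we have $M|_{\mathfrak l^\circ}=\wedge\mathfrak m\otimes K$. Moreover $K\cong(\Delta_PM)|_{\mathfrak l^\circ}$ naturally, up to a shift of bidegree.*

*Proof.* Apply (4.2) with $\mathfrak a=\mathfrak m$. The extreme weights of $\wedge\mathfrak m$ are $\pm h(\lambda)$, and its top part is $\det\mathfrak u$. The weights of $M|_{\mathfrak l}$ lie within $h(\lambda)$ of $\langle\lambda,\sigma\rangle$. So $K$ has pure weight $\langle\lambda,\sigma\rangle$, and the top part of $M|_{\mathfrak l^\circ}$ is $\det\mathfrak u\otimes K$. ∎

### 4.4. Vanishing of extensions

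We use the acyclicity lemma of Peskine–Szpiro [PS]. Let $0\to F_e\to\dots\to F_0$ be a complex of finite free modules over a noetherian local ring of depth at least $e$. If its homology in positive degrees has finite length, then that homology vanishes.

**Proposition 4.5.** *The complex $\operatorname{RHom}(\mathbf E,\mathbf E)$ is concentrated in degree zero, is free over $\Bbbk$, and commutes with base change.*

*Proof.* Compatibility with derived base change follows from Lemma 4.3. Over $\mathbb Z$, each bidegree is a perfect complex. It therefore suffices to prove the vanishing over every field.

**Step 1.** *The complex $E_{d,v}|_{\mathfrak c}$ is locally a complex of free modules in degrees $[-(d-1),0]$.*

The fibre of $\pi\colon G\times^B\mathfrak h\to\mathfrak g$ over a regular matrix $Z$ consists of the flags with $ZV_i\subset V_{i+1}$. The flags with no proper nonzero $Z$-stable member correspond to cyclic vectors up to scale. They form a smooth open set of dimension $d-1$. Since $Z$ has finitely many stable subspaces, induction shows that the complement has dimension at most $d-2$.

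Thus $\pi$ is flat of relative dimension $d-1$ over the regular locus. The claim follows because $E_{d,v}=R\pi_*\mathcal V[d-1]$ for a vector bundle $\mathcal V$.

**Step 2.** *The complex $\operatorname{RHom}(E_{d,v},E_{d,v})=\operatorname{Wh}(E_{d,v})$ lies in degree zero.*

Use induction on $d$. The complement in $\mathfrak c$ of the curve of polynomials $(u-z)^d$ is covered by the étale maps $\mathfrak c_L\cap\mathfrak l^\circ\to\mathfrak c$, for proper Levi subgroups $L$. Over each of these, the block companion matrix is conjugate to the companion matrix. By Lemmas 4.2 and 4.4, $E_{d,v}|_{\mathfrak c}$ lies in degree zero away from the curve.

Suppose that it has cohomology in negative degrees, and localize at a generic point of the support of that cohomology. The local ring has depth at least $d-1$. Step 1 and the acyclicity lemma give a contradiction.

**Step 3.** *Hall products.*

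Let $P,P'\supset B$. By Lemma 2.1,
$$\operatorname{RHom}(m_{P'}E_{L'},m_PE_L)=\operatorname{RHom}(E_{L'},\Delta_{P'}m_PE_L).$$
Apply Corollary 2.3, then the left adjunction of Lemma 2.1, and then Lemma 4.2. This gives a filtration indexed by double cosets $w$, with pieces
$$\operatorname{RHom}(E_{L_w},E_{L_w}),\qquad L_w=L'\cap wLw^{-1}.\tag{4.3}$$
These lie in degree zero by Step 2. ∎

### 4.5. Detecting objects

**Proposition 4.6.** *There is a constant $c$, depending only on $G$ and $\dim\Bbbk$, with the following property. If $M\in\mathbb S^-(G)_\sigma$ and $\Phi(M)$ has no cohomology in negative degrees, then $M$ has no cohomology in degrees below $-c$.*

*Proof.* We say "in low degrees" to mean below a bound depending only on $G$ and $\dim\Bbbk$. It suffices to show that all geometric fibres $M|_Z$ vanish in low degrees. So we may assume that $\Bbbk$ is an algebraically closed field.

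By induction on $\dim G$, the objects $\Delta_PM$ for $P\ne G$ vanish in low degrees. We use descending induction on the dimension of the orbit of $Z$. For regular $Z$, the claim follows from (4.1).

If $Z$ is not regular, then one of its components has at least two Jordan blocks. After conjugation, $Z\in\mathfrak l=\mathfrak g^\lambda$ for a noncentral $\lambda$ with entries $0$ and $1$. Put $h=h(\lambda)$ and $c_0=\langle\lambda,\sigma\rangle$.

Choose $\lambda$-stable complements $\mathfrak a$ to the kernel and $\mathfrak a'$ to the image of $\operatorname{ad}Z$ on $\mathfrak m$. The ranks of $\operatorname{ad}Z$ on $\mathfrak g^{\lambda>0}$ and $\mathfrak g^{\lambda<0}$ agree by duality. So the weights $1$ and $-1$ occur with a common multiplicity $q$ in $\mathfrak a'$, and with multiplicity $h-q$ in $\mathfrak a$.

**Step 1.** *Points $Z'\ne Z$ of $Z+\mathfrak a'$ near $Z$ have orbits of larger dimension than that of $Z$.*

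Enlarge $Z+\mathfrak a'$ to a $\lambda$-stable transversal slice $S$ to the orbit of $Z$. The map $G\times S\to\mathfrak g$ is smooth near $(1,Z)$. So $GZ'\cap S$ has dimension $\dim GZ'-\dim GZ$ at $Z'$. It contains the $\lambda$-orbit of $Z'$, which is a curve.

**Step 2.** *Reduction to a complex with few weights.*

Let $O$ be the localization of $\Bbbk[Z+\mathfrak a']$ at the $\lambda$-invariant functions which do not vanish at $Z$. It is a graded local ring, over which $\omega$ is nondegenerate on $\mathfrak a$. Write $M|_{\operatorname{Spec}O}=\wedge\mathfrak a\otimes K$ as in (4.2). By Step 1 and the descending induction, the cohomology of $K$ in low degrees is supported at $Z$.

The weights of $M|_Z$ lie in $[c_0-h,c_0+h]$. The top weight is absent in low degrees, since it computes $(\Delta_{P_\lambda}M)|_Z$. So in low degrees, the minimal free model of $K$ has generators with weights in $[c_0-q,\,c_0+q)$.

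**Step 3.** *Vanishing.*

Let $I_\pm\subset O$ be the ideal generated by the $q$ coordinates of weight $\pm1$. In low degrees, the support condition gives
$$H^i(K)=H^i(R\Gamma_{I_\pm}K)=H^{i-q}\big(K\otimes_OH^q_{I_\pm}(O)\big).$$
The module $H^q_{I_+}(O)$ has weights $\le-q$, so $H^i(K)$ has weights $<c_0$. The module $H^q_{I_-}(O)$ has weights $\ge q$, so $H^i(K)$ has weights $\ge c_0$. Hence $K$ vanishes in low degrees, and so does $M|_Z$. ∎

*Proof of Theorem 4.1.* The first two claims are Proposition 4.5. By Lemma 4.3, the ring $\mathsf B\otimes\Bbbk$ is finite over $\Bbbk[\mathfrak c]$. By the same lemma, $\Phi$ has bounded amplitude on $\mathbb S^-(G)_\sigma$, and its values have finitely generated cohomology.

The left adjoint $\Psi=-\otimes^L_{\mathsf B\otimes\Bbbk}\mathbf E$ sends bounded above complexes of finite modules to $\mathbb S^-(G)_\sigma$. The unit $\mathrm{id}\to\Phi\Psi$ is an isomorphism on free modules. By bounded amplitude, it is an isomorphism on all such complexes.

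The cone of the counit is then killed by $\Phi$. It vanishes by Proposition 4.6, applied to all its shifts. So $\Phi$ is an equivalence of the bounded above categories. By Proposition 4.6 again, it matches the bounded objects. ∎

## 5. Computation of the ring

In this section $\Bbbk=\mathbb Z$.

**Theorem 5.1.** *The ring $\mathsf B$ attached to $\mathbb S(d)_v$ is isomorphic to $\mathsf A_{\gcd(d,v)}$.*

### 5.1. Central operators

The elements $\xi(Z^j)$, $\eta(Z^j)$ and the coefficients of $c(t)=\det(1-tZ)$ are invariant and supercentral in $\mathrm{Cl}(\mathfrak g)$. So they act naturally on every object of $D(G)$. We need one more series of such operators.

The group element $g=1-tZ$ fixes $Z$. It therefore acts on every equivariant module, as a power series in $t$. Let $e_j,e^j$ be bases of $\mathfrak g$ which are dual for the trace form, and put $a_j=-te_jg^{-1}$. Define the invariant element
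$$\Theta(t)=\sum_{k\ge0}\ \sum_{j_1<\dots<j_k}\xi(a_{j_1})\cdots\xi(a_{j_k})\,\eta(e^{j_k})\cdots\eta(e^{j_1}).$$
The Clifford relations give
$$\Theta\,\xi(a)=\xi\Big(a+\sum_j\omega_Z(a,e^j)a_j\Big)\Theta=\xi(gag^{-1})\,\Theta,$$
$$\eta(b)\,\Theta=\Theta\,\eta\Big(b+\sum_j\omega_Z(a_j,b)e^j\Big)=\Theta\,\eta(g^{-1}bg).$$
Hence the operator $c'(t)=\Theta(t)^{-1}\circ g$ commutes with $G$ and with $\mathrm{Cl}(\mathfrak g)$.

We call $\xi(Z^j)$, $\eta(Z^j)$ and the coefficients of $c(t)$ and $c'(t)$ the *central operators*. They satisfy the following compatibility.

**(C)** On the complex $K$ of Lemma 4.4, the series $c$ and $c'$ act as the products of the corresponding series for the blocks of $L$. The operators $\xi(Z^j)$ and $\eta(Z^j)$ act as the sums of those for the blocks.

Indeed, every term of $\Theta$ containing some $\eta(e^j)$ with $e^j\in\mathfrak m$ kills $K$.

### 5.2. Generators of the endomorphism ring

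**Proposition 5.2.** *The ring $\operatorname{End}(E_{d,v})$ is generated by the central operators.*

*Proof.* The subring they generate contains the image of $\mathbb Z[\mathfrak c]$. By the graded Nakayama lemma, it suffices to work at the nilpotent point $Z_0\in\mathfrak c(\kappa)$, for each algebraically closed field $\kappa$. Put
$$F=\operatorname{End}(E_{d,v})\otimes_{\mathbb Z[\mathfrak c]}\kappa,$$
and let $F'\subset F$ be the $\kappa$-subalgebra generated by the central operators.

Let $\mathcal Y=\pi^{-1}(Z_0)$. By Lemma 4.3 and the proof of Proposition 4.5, $F$ is the part killed by $\xi(\mathfrak n)$ and $\eta(\mathfrak n)$ in
$$M=H^{d-1}(\mathcal Y,\mathcal V)=\operatorname{Hom}(\mathcal V,\omega_{\mathcal Y})^\vee.$$
The scheme $\mathcal Y$ is a local complete intersection. The orbit of the standard flag under $\kappa[Z_0]^\times$ is smooth, open and dense in $\mathcal Y$. In particular, $\mathcal Y$ is reduced.

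The fibre of $\mathcal V$ at the standard flag is generated, as a Clifford module, by one vector killed by $\xi(\mathfrak n)$ and $\eta(\mathfrak n)$. Evaluation on this vector defines an element $\iota\in F$. A map $\mathcal V\to\omega_{\mathcal Y}$ which vanishes on the open orbit is zero. So $\iota$ generates $M$ under the Clifford algebra and $\kappa[Z_0]^\times$.

This group is generated by scalars and the elements $1-tZ_0$, which act as $\Theta(t)c'(t)$. Hence $F'\iota$ generates $M$ as a Clifford module. It is stable under $\wedge(\mathfrak j\oplus\mathfrak j)$, so (4.1) gives $F=F'\iota$. Comparing dimensions gives $F=F'$. ∎

### 5.3. The coprime case

From now on $d$ and $v$ are coprime. Fix integers $a,b$ with $ad+bv=1$. The pairs of series $(c,c')$ and $(c^ac'^b,\ c^{-v}c'^d)$ generate the same ring.

**Proposition 5.3.** *There is an isomorphism $\operatorname{End}(E_{d,v})\cong R_1=\mathbb Z[z]\otimes\wedge[\xi,\eta]$ under which*
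$$c^ac'^b=1-tz,\qquad c^{-v}c'^d=1+\frac{t\xi\eta}{1-tz},\qquad \xi(Z^j)=z^j\xi,\qquad\eta(Z^j)=z^j\eta.$$

*Proof.* We first work over $\mathbb Q$. Put $\bar z=\operatorname{Tr}Z/d$, $\xi=\xi(1)$ and $\eta=\eta(1)$. The splitting $\mathfrak g=\mathfrak{sl}_d\oplus\mathbb Q$ gives
$$E_{d,v}=E^0\otimes\mathbb Q[\bar z]\otimes\wedge[\xi,\eta],\qquad \operatorname{End}(E_{d,v})=\mathsf B^0\otimes\mathbb Q[\bar z]\otimes\wedge[\xi,\eta],$$
where $\mathsf B^0=\operatorname{End}(E^0)$. We claim that $\mathsf B^0=\mathbb Q$.

By coprimality, $\Delta_P=0$ for all $P\neq G$, and $\mathbf E=E_{d,v}$. By [PT1, Theorem 1.2], the localized K-group of $\mathbb S(d)_v$ over $\mathbb C$ has rank one. Theorem 4.1 then shows that $\mathsf B^0\ne0$.

By Lemma 4.4, every object of $\mathbb S(d)_v$ is supported where $Z$ has a single eigenvalue. So $\mathsf B^0$ is finite dimensional. It is local by Proposition 5.2.

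The support of a factorization in $\mathbb S(d)_v$ consists of commuting triples and is stable under scaling $X$ and $Y$. So $Z$ has a single eigenvalue on it. Cyclic permutation of $X,Y,Z$ preserves $\mathbb S(d)_v$, so the same holds for $X$ and $Y$. Therefore the total Ext module of two objects is finite over $\mathbb Q[\operatorname{Tr}X,\operatorname{Tr}Y,\operatorname{Tr}Z]$.

Apply this to the object corresponding to the simple module $\mathbb Q$. There $\operatorname{Tr}Z$ acts by zero, while $\operatorname{Tr}X$ and $\operatorname{Tr}Y$ have cohomological degree one. So $\dim\operatorname{Ext}^i(\mathbb Q,\mathbb Q)$ grows at most linearly in $i$.

If $\mathsf B^0\ne\mathbb Q$, then $\operatorname{Ext}^i_{\mathsf B^0}(\mathbb Q,\mathbb Q)\ne0$ for all $i\geq 0$. Since $\dim\operatorname{Ext}^i_{\wedge[\xi,\eta]}(\mathbb Q,\mathbb Q)=i+1$, the growth would be at least quadratic. This proves the claim.

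All endomorphisms of $E^0$ of positive degree therefore vanish. So we may compute the central operators by setting the traceless variables to zero:
$$c=(1-t\bar z)^d,\qquad c'=(1-t\bar z)^v\Big(1+\frac{t\xi\eta}{d(1-t\bar z)}\Big),\qquad\xi(Z^j)=\bar z^j\xi,\qquad\eta(Z^j)=\bar z^j\eta.$$
With $z=\bar z-\frac bd\xi\eta$, these become the stated formulas. Over $\mathbb Z$, the endomorphism ring is torsion free and generated by these operators, so it is $R_1$. ∎

### 5.4. Splits and merges

Write $E_n=E_{nd,nv}$. For a composition $\mathbf n$ of $n$, let $E_{\mathbf n}$ be the Hall product of $\boxtimes_iE_{n_i}$. Then $\mathbf E=\bigoplus_{\mathbf n}E_{\mathbf n}$.

Let $P$ be the upper or the lower block triangular subgroup with blocks of size $d$. By Lemma 4.2, the functor $\Delta_P$ gives a ring homomorphism
$$\varepsilon_n\colon\operatorname{End}(E_n)\to\operatorname{End}(E_1^{\boxtimes n})=R_n.$$
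The equation of the complement of $\mathfrak l^\circ$ is not a zero divisor in $R_n$, so we may compute $\varepsilon_n$ on $\mathfrak l^\circ$.

By (C) and Proposition 5.3, $\varepsilon_n$ sends $c^ac'^b$ to $\mathsf e(t)$ and $c^{-v}c'^d$ to $\gamma(t)$. It sends $\xi(Z^j)$ and $\eta(Z^j)$ to $\sum z_i^j\xi_i$ and $\sum z_i^j\eta_i$. By Proposition 5.2, it does not depend on the choice of $P$, and its image is $\mathsf H_n$. In particular, the part of $\operatorname{End}(E_n)$ of bidegree zero is $\mathbb Z$.

By adjunction, the isomorphisms of Lemma 4.2 give maps
$$\mathrm{spl}_{\mathbf n}\colon E_n\to E_{\mathbf n},\qquad \mathrm{mer}_{\mathbf n}\colon E_{\mathbf n}\to E_n.$$
They are unique up to sign, and transitive in $\mathbf n$ up to sign.

Put $\mathfrak d=\prod_{i<j}(z_i-z_j)^2$. By the Vandermonde determinant, the sums $\sum z_i^j\xi_i$ and $\sum z_i^j\eta_i$ generate $R_n[\mathfrak d^{-1}]$ over $\mathbb Z[z_1,\dots,z_n,\mathfrak d^{-1}]$. It follows that $R_n[\mathfrak d^{-1}]$ is a Galois extension of $\mathsf H_n[\mathfrak d^{-1}]$ with group $\mathfrak S_n$, and that $\mathsf H_{\mathbf n}[\mathfrak d^{-1}]$ is its ring of $\mathfrak S_{\mathbf n}$-invariants. We write $\operatorname{Sym}$ for the sum over $\mathfrak S_n$.

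**Proposition 5.4.** *The map $\varepsilon_n$ identifies $\operatorname{End}(E_n)$ with $\mathsf H_n$, and*
$$\operatorname{Hom}(E_n,E_{\mathbf n})=\mathsf H_{\mathbf n}\cdot\mathrm{spl}_{\mathbf n}.$$
*After possibly replacing $\eta$ by $-\eta$, splits and merges act on these modules by the formulas of Subsection 1.2, up to sign.*

*Proof.* By Lemma 2.1, $\operatorname{Hom}(E_n,E_{\mathbf n})$ is free on $\mathrm{spl}_{\mathbf n}$ over $\bigotimes_i\operatorname{End}(E_{n_i})$. Splits act through the maps induced by the functors $\Delta_P$, by naturality.

Assume inductively that $\varepsilon_m$ is injective for $m<n$, and let $\mathbf n\ne(n)$. The map
$$\mathsf H_{\mathbf n}\to\mathsf H_n,\qquad f\mapsto\varepsilon_n(\mathrm{mer}_{\mathbf n}\,f\,\mathrm{spl}_{\mathbf n})$$
is $\mathsf H_n$-linear. So it has the form
$$f\mapsto\sum_{w\in\mathfrak S_n/\mathfrak S_{\mathbf n}}w(k_{\mathbf n}f)$$
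for a unique $k_{\mathbf n}\in\mathsf H_{\mathbf n}[\mathfrak d^{-1}]$ of bidegree zero. Write $k_n$ for $k_{(1,\dots,1)}$, with $k_1=1$. Transitivity gives
$$k_n=\pm k_{\mathbf n}\prod_ik_{n_i}.\tag{5.1}$$

**Step 1.** *The element $k_n$ is a unit in $R_n[\mathfrak d^{-1}]$.*

Let $z=(z_i)$ be a point with distinct coordinates over any field. Let $Z\in\mathfrak c_L\cap\mathfrak l^\circ$ have blocks with characteristic polynomials $(u-z_i)^d$. The unit of adjunction and the merge give maps
$$E_1^{\boxtimes n}\to\Delta_PE_{(1,\dots,1)}\to\Delta_PE_n$$
whose composite is an isomorphism. The first map commutes with the endomorphisms of $E_1^{\boxtimes n}$.

Apply Lemma 4.4 at $Z$. In the fibre of $\operatorname{Wh}(E_n)$ over the characteristic polynomial of $Z$, the identity is then the merge of an element $f$ on which $\mathbb Z[\mathfrak c_L]\subset R_n$ acts through the point $Z$. Such an $f$ vanishes at $wz$ for all $w\ne1$. Evaluating at $z$ gives $k_n(z)f(z)=1$.

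**Step 2.** *Up to sign, for some $\beta\in\mathbb Z$,*
$$k_2=\zeta^{(\beta)}_{12}:=1+\beta\,\frac{(\xi_1-\xi_2)(\eta_1-\eta_2)}{z_1-z_2}.$$

The element $(z_1-z_2)k_2=\operatorname{Sym}(z_1k_2)-z_2\operatorname{Sym}(k_2)$ lies in $R_2$. With Step 1, this gives $\pm k_2=1+Q/(z_1-z_2)$, where $Q$ is an integral combination of the $\xi_i\eta_j$.

The merges of $1$, $\xi_1$ and $\eta_1$ have no pole. So $Q$ is symmetric, and is killed by $\xi_1-\xi_2$ and by $\eta_1-\eta_2$. This forces the stated form.

**Step 3.** *We have $k_n=\pm\prod_{i<j}\zeta^{(\beta)}_{ij}$, and $\varepsilon_n$ is injective.*

Apply (5.1) to the compositions $(1,\dots,2,\dots,1)$. It shows that $\varphi=k_n/\prod_{i<j}\zeta^{(\beta)}_{ij}$ is fixed by all adjacent transpositions, hence symmetric.

The residues of $\operatorname{Sym}\prod\zeta^{(\beta)}_{ij}$ along $z_i=z_j$ cancel in pairs. So this sum is a polynomial of bidegree zero, namely $n!$. Therefore $n!\varphi=\operatorname{Sym}(k_n)$ is an integer, and $\varphi=\pm1$ by Step 1.

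It follows that $\mathrm{mer}\circ\mathrm{spl}=\pm n!$ for the composition $(1,\dots,1)$. If $\varepsilon_n(x)=0$, then $\mathrm{spl}\circ x=0$, so $n!x=0$. Hence $x=0$ by Proposition 4.5.

This completes the induction. By (5.1), all merges have the required form, with $\zeta^{(\beta)}$ in place of $\zeta$.

**Step 4.** *We have $\beta=\pm1$.*

For $\mathbf n=(1,n-1)$, the merge of $z_1^j\xi_1\eta_1$ is
$$\sum_iz_i^j\xi_i\eta_i\prod_{l\ne i}\Big(1+\frac{\beta\,\xi_l\eta_l}{z_i-z_l}\Big).$$
By partial fractions, this is the coefficient of $t^{j+1}$ in
$$\frac{\gamma(t)^\beta-1}{\beta}=\sum_{m\ge1}\frac1m\binom{\beta-1}{m-1}(\gamma(t)-1)^m.$$
For $\beta=0$, use the right side. Being merges, these coefficients lie in $\mathsf H_n$.

Suppose that a prime $p$ divides $\beta$, and take $n\ge2p$. The generators of $\mathsf H_n$ are related triangularly over $\mathbb Q$ to power sums. So in total degree at most $2p$, they satisfy no relation other than supercommutativity.

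Let $\gamma_1$ be the linear coefficient of $\gamma(t)$. In the coefficient of $t^p$ above, the monomial $\gamma_1^p$ occurs with coefficient $\frac1p\binom{\beta-1}{p-1}$. This is not an integer, because $\binom{\beta-1}{p-1}\equiv\pm1\pmod p$. This contradiction shows that $\beta=\pm1$.

Finally, $\eta\mapsto-\eta$ changes the sign of $\beta$. It preserves $\mathsf H_n$, since it inverts $\gamma(t)$. ∎

### 5.5. Proof of Theorem 5.1

The ring $\mathsf B=\operatorname{End}(\mathbf E)$ acts on $\operatorname{Hom}(E_n,\mathbf E)=\bigoplus_{\mathbf n}\mathsf H_{\mathbf n}$. By Proposition 5.4, it suffices to show that this action is faithful, and that $\mathsf B$ is generated by multiplications, splits and merges.

Fix compositions $\mathbf m$ and $\mathbf n$. A double coset $w$ corresponds to a matrix of nonnegative integers with row sums $\mathbf m$ and column sums $\mathbf n$. Let $\mathsf H_w$ be the tensor product of the rings $\mathsf H_e$ over its nonzero entries $e$.

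By (4.3), the bimodule $\operatorname{Hom}(E_{\mathbf m},E_{\mathbf n})$ has a filtration, increasing for the Bruhat order, with pieces $\mathsf H_w$. By functoriality, $\mathsf H_{\mathbf m}$ and $\mathsf H_{\mathbf n}$ act on $\mathsf H_w$ through their natural inclusions. In particular, there is no $\mathfrak d$-torsion.

After inverting $\mathfrak d$, these pieces have disjoint supports as bimodules, so the filtration splits canonically. By Galois theory, we also have
$$\operatorname{Hom}_{\mathsf H_n}(\mathsf H_{\mathbf m},\mathsf H_{\mathbf n})[\mathfrak d^{-1}]=\bigoplus_w\mathsf H_w[\mathfrak d^{-1}].$$
The action map respects the two decompositions.

For $f\in\mathsf H_w$, define $D_w(f)\colon E_{\mathbf m}\to E_{\mathbf n}$ as the composite of four operations.

1. Split $\mathbf m$ into the entries of the matrix, read by rows.
2. Multiply by $f$.
3. Pass to the order by columns along a reduced word, exchanging two adjacent parts by a merge followed by a split.
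4. Merge to $\mathbf n$.

Expand the merge formula. The operator $D_w(f)$ has components only at double cosets $w'\le w$. Its component at $w$ is $\pm f$ times a product of units $\zeta_{ij}$.

So the localized action map is surjective on each component. A surjective endomorphism of a noetherian module is bijective. Hence the action is faithful.

It follows that $D_w(f)$ lies in the step $\le w$ of the filtration. Its class in the graded piece defines a map $\mathsf H_w\to\mathsf H_w$ of bidegree zero, which becomes a bimodule automorphism after inverting $\mathfrak d$. The rings $\mathsf H_{\mathbf m}$ and $\mathsf H_{\mathbf n}$, together with $\mathfrak d^{-1}$, generate $\mathsf H_w[\mathfrak d^{-1}]$. So this map is multiplication by the class of $D_w(1)$.

That class is an integer which is invertible in $\mathsf H_w[\mathfrak d^{-1}]$, hence it is $\pm1$. Therefore
$$\operatorname{Hom}(E_{\mathbf m},E_{\mathbf n})=\bigoplus_wD_w(\mathsf H_w).\tag{5.2}$$
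This proves Theorem 5.1, and with it Theorem 1.1. ∎

### 5.6. Proof of Corollary 1.2

(1) The ring $\mathsf A_1=R_1$ is the Clifford algebra of Subsection 2.2 for $GL_1$. Apply (2.1).

(2) Setting the odd variables to zero turns merges into transfer maps. By (5.2), the part of $\mathsf A_n$ of bidegree zero is then
$$\operatorname{End}_{\mathfrak S_n}\Big(\bigoplus_{\mathbf n}\mathbb Z[\mathfrak S_n/\mathfrak S_{\mathbf n}]\Big).$$
This ring is Morita equivalent to the classical Schur algebra $S(n,n)$, whose simple modules over any field are indexed by the partitions of $n$. The generating series of the total number is
$$\prod_{\substack{0\le a<b\\ \gcd(a,b)=1}}\ \prod_{k\ge1}\frac1{1-q^{bk}}=\prod_{m\ge1}\frac1{(1-q^m)^m},$$
which is MacMahon's function.

(3) If $n!$ is invertible, then each $E_{\mathbf n}$ is a summand of $E_{(1,\dots,1)}$, since merging after splitting is multiplication by $\pm\prod n_i!$. So $\mathsf A_n\otimes\Bbbk$ is Morita equivalent to $\operatorname{End}(E_{(1,\dots,1)})\otimes\Bbbk$.

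By (5.2), this algebra is free of rank $n!$ over $R_n\otimes\Bbbk$. It is generated over $R_n\otimes\Bbbk$ by
$$\tau_i=s_i+\frac{(\xi_i-\xi_{i+1})(\eta_i-\eta_{i+1})}{z_i-z_{i+1}}(1-s_i),$$
where $s_i$ are the adjacent transpositions. It is an affine wreath product algebra, cf. [Sa, MM].

The $\tau_i$ permute the odd variables. So the odd variables generate a nilpotent ideal, with quotient $\Bbbk[z_1,\dots,z_n]\rtimes\mathfrak S_n$. The claim follows by dévissage. ∎
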